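# Asymptotic completeness in massive local quantum field theory with a stress-energy tensor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove asymptotic completeness, at all energies and in every spacetime dimension, for Haag–Kastler theories with a mass gap that satisfy three conditions. There is a stress-energy tensor; detectors have finite integrated counting rates on states of bounded energy; and limits of such states carry no charge absent from the Hilbert space. None of the conditions refers to large times, and the existence of particles is not assumed. Embedded mass shells are allowed. It follows that the asymptotic functionals of Araki and Haag converge on all states of bounded energy.

## 1. Introduction

Haag–Ruelle theory constructs scattering states, but the general axioms do not imply that these states span the Hilbert space. Haag and Swieca [HS] asked in 1965 which structural properties of a theory guarantee that they do. Buchholz [B2, §3] posed the related problems of whether the functionals

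$$\sigma^{(t)}_\omega(C)=\int\omega(C(t,x))\,dx$$

converge as $t\to\infty$, and whether their limits are non-zero. He conjectured that in a theory with a stress-energy tensor the asymptotic particles carry all the energy and momentum.

The best previous results known to me are the following.

* Araki and Haag [AH] proved convergence on scattering states.
* Dybalski [D2] assumed a stress-energy tensor and an integrability condition $L^{(1)}$. He proved that the limit points of $\sigma_\omega^{(t)}$ are non-zero, and left convergence and completeness open.
* Dybalski and Gérard [DG] proved convergence of certain coincidence arrangements of detectors, and showed that their ranges span the scattering states. This restates completeness in terms of observables at infinite time.
* Kruse [K] proved convergence of single detectors on absolutely continuous states below the three-particle threshold. He obtained two-particle completeness on the absolutely continuous subspace, assuming that every such state triggers a detector at infinite time.
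* Among interacting massive models, completeness is known for integrable theories [L], and for weakly coupled $P(\phi)_2$ in the two- and three-particle regions [SZ, CD].

See [K, HPR] for the recent status. One obstacle is that the $N$-body proofs [SS, G, Y] need a quadratic dispersion relation.

This paper derives full asymptotic completeness from conditions at a fixed time. The main new step is Proposition 4, which says that the time-averaged stress-energy tensor is a positive semidefinite matrix up to a power-law error. This replaces the Graf vector field of $N$-body theory.

Several ideas are borrowed: interaction Morawetz identities [CKSTT, PV], convex propagation observables [G, Y], Deift–Simon wave operators [DS], the splitting of a state into two copies of the Hilbert space [DeG], and the inductive proof of the Mourre estimate [FH].

The result is a theorem about the axiomatic framework. I do not verify its hypotheses in an interacting model. It does not cover massless particles, or charges that cannot be carried by local Bose or Fermi fields.

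## 2. Setting and results

Let $O\mapsto\mathfrak A(O)$ be a local, Poincaré covariant net of von Neumann algebras over $\mathbb R^{1+s}$, $s\ge1$, acting on $\mathcal H$. Let $\mathfrak A$ be its quasilocal $C^*$-algebra. The vacuum $\Omega$ is cyclic, and $\omega_0=\langle\Omega,\cdot\,\Omega\rangle$. The energy-momentum $P=(H,\mathbf P)$ satisfies the spectrum condition, and the mass operator satisfies $M\ge m>0$ on $\Omega^\perp$.

The net may contain Fermi fields. In that case operators are taken homogeneous, and commutators, tensor products, truncated functions and Fock spaces are graded.

Write $P_E=1_{[0,E]}(H)$, $\mathcal H_E=P_E\mathcal H$ and $\mathcal D=\bigcup_E\mathcal H_E$. Let $\mathcal S_E$ be the set of normal states supported in $\mathcal H_E$. Translates are written $A(t,x)$, $A(x)$ or $A(t)$. The spacetime smearing of $A$ with $f$ is $A_f$, and $O_r$ is the double cone of radius $r$ at the origin.

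We use the cluster theorem [AHR, F]: if $A,B$ are bounded and $[A(t),B]=0$ for $|t|\le d$, then

$$|\omega_0(AB)-\omega_0(A)\omega_0(B)|\le c_Nd^{-N}\|A\|\|B\|\qquad\text{for all }N.\tag{1}$$

A sesquilinear form $A$ on $\mathcal D$ is *almost local* if there are $A^{(r)}\in\mathfrak A(O_r)$, with norms polynomially bounded in $r$, such that $\|P_E(A-A^{(r)})P_E\|=O(r^{-\infty})$ for each $E$.

Let $\mathcal Q$ consist of the almost local forms with compact energy-momentum transfer. They are operators on $\mathcal D$. By smearing the approximants one can arrange $\|(A-A^{(r)})P_E\|=O(r^{-\infty})$, so $\mathcal Q$ is a $*$-algebra.

A *detector* is an even almost local form $C$ with $C\Omega=C^*\Omega=0$. A *creator* is an operator $B\in\mathcal Q$ with $B^*\Omega=0$.

### Hypotheses

**(T) Stress-energy tensor.** There are hermitian detectors $\theta^{\mu\nu}=\theta^{\nu\mu}\in\mathcal Q$ with $\partial_\mu\theta^{\mu\nu}=0$ and $\int[\theta^{0\nu}(x),A]\,dx=[P^\nu,A]$ for all $A\in\mathcal Q$.

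**(F) Finite counting rates.** For every detector $C$ and every $E$,
$$\sup_{\omega\in\mathcal S_E}\int|\omega(C(x))|\,dx<\infty.$$

**(N) No missing charges.** For every $E$, all weak* limit points of $\mathcal S_E$ in $\mathfrak A^*$ are normal.

Condition (T) holds if the translations are generated by a conserved symmetric Wightman tensor $T^{\mu\nu}$ that obeys polynomial energy bounds and is affiliated with the net. Take $\theta=T(f)-\omega_0(T(f))$, where $\int f=1$ and $\hat f$ is supported in a small ball. To get local approximants, write $f=f_0*f_1$ with $f_0\in C_c^\infty$ and cut off the spectrum of $|T(f_0)|$.

Condition (F) is Condition $L^{(1)}$(a) of [D2], required for all almost local detectors. For $C=L^*L$ with $L$ bounded, almost local in norm and energy-decreasing, the bound is a theorem of Buchholz [B1].

Condition (N) cannot be dropped, as the even part of a free field shows. In a theory with localizable charges it is meant to be imposed on the Doplicher–Roberts field net.

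We use (F) and (N) only through the following fixed-time inequality.

**(D) Detectability.** For each $E$ there are finitely many $L_i\in\mathcal Q$, with energy transfer in $(-\infty,0)$, such that
$$\|\psi\|^2\le|\langle\Omega,\psi\rangle|^2+\sum_i\int\|L_i(x)\psi\|^2dx,\qquad\psi\in\mathcal H_E.$$

Massive free scalar and Dirac fields satisfy (T) and (D), with $L_i$ smeared annihilation operators.

### Results

Let $\mathcal K\subset\Omega^\perp$ be the closed span of all eigenvectors of $M$ with non-zero eigenvalue. The *velocity support* of $\xi\in\mathcal K\cap\mathcal D$ is the support of its spectral measure for $\mathbf P/H$.

Let $V$ be a bounded open neighbourhood of the velocity support. A *$V$-family* for $\xi$ consists of operators $A_t$ localized in the domain of dependence of $\{t\}\times tV$, with $\|A_t\|$ polynomially bounded and $A_t\Omega\to\xi$ as $t\to\infty$.

**Theorem A.** *Assume (T) and (D).*

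1. *Such $V$-families always exist. If $A_{j,t}$ are $V_j$-families for $\xi_j$ and the $V_j$ have disjoint closures, then*
$$\xi_1\times\dots\times\xi_n:=\lim_{t\to\infty}A_{1,t}\cdots A_{n,t}\Omega$$
*exists and depends only on the $\xi_j$.*

2. *(Asymptotic completeness.) The map $a^*(\xi_1)\cdots a^*(\xi_n)\Omega\mapsto\xi_1\times\dots\times\xi_n$ extends to a unitary $\mathcal W$ from the Fock space $\Gamma(\mathcal K)$ onto $\mathcal H$. It intertwines the translations.*

3. *For every detector $C$, as forms on $\mathcal D$,*
$$\lim_{t\to\infty}\int C(t,x)\,dx=\mathcal W\,d\Gamma(C^+)\,\mathcal W^*,\qquad C^+=\sum_{\mu>0}1_{\{\mu\}}(M)\int C(x)\,dx\;1_{\{\mu\}}(M).$$

**Theorem B.** *Conditions (T), (F) and (N) imply (D), and hence the conclusions of Theorem A.*

The same statements hold for $t\to-\infty$, so the $S$-matrix is unitary. The mass operator has no singular continuous spectrum. The functionals $\sigma^{(t)}_\omega$ converge on every detector for every $\omega\in\mathcal S_E$. Since $P=\mathcal W\,d\Gamma(P)\mathcal W^*$, Buchholz's conjecture holds for these theories.

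For isolated mass shells, Haag–Ruelle creation operators are $V$-families up to $O(t^{-\infty})$, so $\mathcal W$ is the usual wave operator. For embedded shells we need no regularity assumption of the kind made in [D1, Du].

Sections 3–8 prove Theorem A, and Section 9 proves Theorem B. The appendix settles, without extra hypotheses and for $s\ge3$, a further question of [D2] about the spectrum of space translations.

## 3. Packets

Constants may depend on energy bounds and on fixed operators and cutoff functions. The letters $c$ and $\alpha>0$ denote constants that may change from line to line.

### 3.1 The cluster expansion

Let $A_1,\dots,A_n\in\mathcal Q$, let $|t_i-t_j|\le T$ with $T\ge1$, and let $d=\operatorname{diam}\{x_i\}$. The truncated vacuum expectation values satisfy

$$|\omega_0^{\rm tr}(A_1(t_1,x_1),\dots,A_n(t_n,x_n))|\le c_N(1+d/T)^{-N}.\tag{2}$$

Indeed, they are bounded. If $d\gg T$, the points split into two groups at distance at least $d/n$. Replace each $A_i$ by its approximant of radius $d/8n$ and apply (1).

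A *packet operator at time $t$* is a finite sum of terms

$$\int d\mathbf y\,f(\mathbf y)\int\mu_{\mathbf y}(d\boldsymbol\tau)\,B_1(t+\tau_1,y_1)\cdots B_n(t+\tau_n,y_n),\qquad n\ge0.$$

Here the $B_j$ are creators, and the $\mu_{\mathbf y}$ are complex measures each of whose absolute moments is bounded uniformly in $\mathbf y$. Applying such an operator to $\Omega$ gives a *packet* $\Psi$.

The tuples $\mathbf y$ with $f(\mathbf y)\neq0$ are the *configurations* of $\Psi$, and their entries are its *points*. We write $\|f\|$ for the $L^2$ norm of the coefficients of all the terms. In a family of packets, the creators and the moment bounds are fixed.

An *observable* is an expression

$$X=\int k(\mathbf z)\,C_1(t_1,z_1)\cdots C_l(t_l,z_l)\,d\mathbf z,\qquad l\ge0,$$

with $k$ bounded and $C_i\in\mathcal Q$ detectors. We also allow finite sums and time averages of such expressions. We abbreviate $C[k]=\int k(x)C(x)\,dx$.

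**Lemma 1.** *Suppose that the times of $\Psi_1$, $\Psi_2$ and $X$ lie in an interval of length $T\ge1$. Expand the vacuum expectation value in $\langle\Psi_1,X\Psi_2\rangle$ as a sum over partitions of products of truncated functions.*

*(a) A partition contributes only if each block contains a point of $\Psi_1$ and a point of $\Psi_2$.*

*(b) The integrals converge absolutely and are $\lesssim T^c\|k\|_\infty\|f_1\|\|f_2\|$.*

*(c) The region in which some block has diameter at least $d$ contributes at most $c_N(T/d)^N$ times this bound.*

*Proof.* In a block without a point of $\Psi_2$, every operator annihilates $\Omega$. In a block without a point of $\Psi_1$, every adjoint annihilates $\Omega$. In both cases the truncated function vanishes, whatever the order of the factors. This proves (a).

By (2) and the moment bounds, each block contributes at most $c_N(1+\operatorname{diam}/T)^{-N}$. Fix the configuration of either packet. By (a), this fixes a point in every block, so the integral over all the other points is $O(T^c)$. Schur's test gives (b) and (c). ∎

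In particular, packets are defined for all square integrable $f$. We use (c) only when $T\lesssim d^{3/4}$. The error is then $O(d^{-\infty})$ times the norms of the coefficients, and we call it *negligible*.

### 3.2 Every state of bounded energy is a packet

Fix $E$, and take the operators $L_i$ given by (D) at energy $E+m$. They lower the energy by at least some $\delta>0$. Define the *frame*

$$\Phi\psi=\big(\langle\Omega,L_{i_n}(y_n)\cdots L_{i_1}(y_1)\psi\rangle\big)_{0\le n\le(E+m)/\delta,\ i_1,\dots,i_n}.$$

Since $\Phi^*f$ is a packet, $\Phi$ is a bounded map into a finite sum of $L^2$ spaces. Iterating (D) gives $\|\Phi\psi\|\ge\|\psi\|$ on $\mathcal H_{E+m}$. Hence $P_{E+m}\Phi^*$ has a right inverse of norm at most one.

Choose a real $\chi\in C_c^\infty(-\infty,E+m/2)$ equal to $1$ on $[0,E]$. Every $\psi\in\mathcal H_E$ then has the form

$$\psi=\Psi[f]:=\chi(H)\Phi^*f,\qquad\|f\|\le\|\psi\|.\tag{3}$$

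This is a packet, because $\chi(H)$ is an integral of time translations against a Schwartz function. By time translation, $\psi$ is also a packet at any other time, with the same bounds. Note that (3) implies that $\mathcal H$ is separable.

From now on, $O(\cdot)$ for an operator on $\mathcal D$ refers to its norm on each $\mathcal H_E$. By (3) and Lemma 1, an equal-time observable converges absolutely and is $O(\|k\|_\infty)$. In particular, (D) implies (F).

Applying (T) to the vectors $A\Omega$ gives $\theta^{0\nu}[1]=P^\nu$. For bounded Lipschitz $g$, integration by parts gives

$$i[H,\theta^{0\nu}[g]]=\sum_i\theta^{i\nu}[\partial_ig].\tag{4}$$

For a detector $C\in\mathcal Q$ we also have

$$[\theta^{0\nu}[g],C[k]]=[P^\nu,C][gk]+O(\operatorname{Lip}(g)\|k\|_\infty).\tag{5}$$

To see this, note that by (T) the remainder is $\iint(g(y)-g(x))k(x)[\theta^{0\nu}(y),C(x)]$. In its cluster expansion, partitions that separate $x$ from $y$ cancel in the commutator. In the other partitions $|g(y)-g(x)|$ is at most $\operatorname{Lip}(g)$ times the diameter of a block, and (2) absorbs this diameter.

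### 3.3 Splitting a packet

A *colouring* assigns the colour 1 or 2 to each point of each configuration. It defines a vector $\Psi'\in\mathcal H\otimes\mathcal H$: replace each creator $B$ by $B\otimes1$ or $1\otimes B$ according to its colour, and $\Omega$ by $\Omega\otimes\Omega$.

For an observable $X$, define $X'$ by replacing each $C_i$ by $C_i\otimes1+1\otimes C_i$. Thus $H'=H\otimes1+1\otimes H$.

A colouring is *$d$-stable* if the following holds. Whenever two configurations $\mathbf x,\mathbf y$ are within Hausdorff distance $d$ and $|x_i-y_j|\le d$, the points $x_i$ and $y_j$ have the same colour. For example, colouring by two regions more than $d$ apart is $d$-stable.

**Lemma 2.** *For a $d$-stable colouring the following hold up to negligible errors.*

*(a) $\langle\Psi,X\Psi\rangle=\langle\Psi',X'\Psi'\rangle$.*

*(b) In $X'\Psi'$ one may omit $C_i\otimes1$ if its position stays at distance at least $d$ from all points of colour 1. The same holds for $1\otimes C_i$ and colour 2.*

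*(c) For each $E$ there is a bounded operator $J:\mathcal H\otimes\mathcal H\to\mathcal H$ with the following property. Put $J_t=e^{itH}Je^{-itH'}$, and count $t$ among the times in Lemma 1. Then $J_tX'\Psi'=X\Psi$ whenever $X\Psi\in\mathcal H_E$.*

*Proof.* Lemma 1 applies to the tensor product theory. There, a truncated function vanishes if its arguments come from both factors. Otherwise it equals the original truncated function.

For (a), discard the region where some block has diameter larger than $d$. By Lemma 1(a), the two configurations are then within Hausdorff distance $d$. So every block has a single colour, and the two expansions agree.

For (b), expand the squared norm of the omitted term. The block containing $C_i\otimes1$ must contain a point of colour 1, so its diameter is at least $d$.

For (c), define $\Phi'$ on $\mathcal H\otimes\mathcal H$ by replacing $L_i$ with $L_i\otimes1+1\otimes L_i$ in $\Phi$. Let $J=\Phi^{-1}\Phi'$, where $\Phi^{-1}$ is a bounded left inverse of $\Phi|_{\mathcal H_E}$. We may take $t=0$. Compare the expansions of $\langle\Phi^*f_1,X\Psi\rangle$ and $\langle\Phi'^*f_1,X'\Psi'\rangle$. In a block of diameter at most $d$, all points of $\Psi$ have one colour, so the block has the same value in both expansions. Hence $\Phi X\Psi-\Phi'X'\Psi'$ is negligible. Apply $\Phi^{-1}$. ∎

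### 3.4 Regions without energy are empty

Put $h=\theta^{00}$ and $p=\theta^{01}$. To apply functional calculus we use the bounded operators $\hat X=\kappa(H)X\kappa(H)$. Here $\kappa\in C_c^\infty(\mathbb R)$ is real and equals $1$ on an interval so large that the hats have no effect on the packets in question.

**Lemma 3.** *Fix $E$, and let $\delta$ be as in §3.2. Let $g:\mathbb R^s\to[0,1]$ have Lipschitz constant $\epsilon\le1$, and let $\zeta\in C_c^\infty(-\infty,\delta)$.*

*(a) $h[g]\ge-c\,\epsilon^\alpha$ on $\mathcal H_E$.*

*(b) For a unit vector $\psi\in\mathcal H_E$, the vector $\zeta(\hat h[g])\psi$ is within $O(\epsilon)$ of a packet with $\|f\|\le1$ and no point in $\{g=1\}$. The packet operator and its coloured versions have energy transfer at most $E+m/2$.*

*(c) For two such functions $g_1,g_2$ and a unit vector $\Xi\in\mathcal H_E\otimes\mathcal H_E$, the vector $\zeta(\hat h[g_1]\otimes1+1\otimes\hat h[g_2])\Xi$ is within $O(\epsilon)$ of a coloured packet $\Psi'$ with $\|f\|\le1$ and no point of colour $i$ in $\{g_i=1\}$, for $i=1,2$.*

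*Proof.* The idea is that $h[g]$ generates a position-dependent time shift. Write $\psi=\Psi[f]$. Obtain $\Psi_\lambda$ by adding $\lambda g(y_j)$ to the time argument of the creator at $y_j$, for every $j$.

Since $h[g]\Omega=0$, the vector $ih[g]\Psi_\lambda$ is a sum of terms in which one creator $B$, located at $y$, is replaced by

$$i[h[g],B]=g(y)\dot B+i\int(g(x)-g(y))[h(x),B]\,dx.$$

The first terms add up to $\partial_\lambda\Psi_\lambda$. The squared norm of the rest is estimated as in (5), with $T\sim1+|\lambda|$. Duhamel's formula gives

$$\|e^{i\lambda\hat h[g]}\Psi[f]-\Psi_\lambda\|\lesssim\epsilon(1+|\lambda|)^c\|f\|.\tag{6}$$

Write $\zeta(u)=\int\check\zeta(\lambda)e^{i\lambda u}d\lambda$. Then $\zeta(\hat h[g])\psi$ is within $O(\epsilon)$ of the packet $\int\check\zeta(\lambda)\Psi_\lambda\,d\lambda$.

Each creator $L_i^*$ has energy transfer at least $\delta$. So, for a fixed configuration, the integrand of $\Psi_\lambda$ has $\lambda$-frequencies in $[\delta\sum_jg(y_j),\infty)$. Configurations with a point in $\{g=1\}$ therefore drop out. The bound on the energy transfer comes from the time integration that defines $\chi(H)$. This proves (b).

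Estimate (6) bounds the norm of an operator acting on $f$, so it passes to tensor products. The same argument then gives (c).

For (a), choose $\zeta\in C_c^\infty(-\infty,0)$ within $2\sigma$ of $\min(u,0)$ on the spectrum of $\hat h[g]$, with derivatives bounded by powers of $1/\sigma$. Now all configurations drop out. Hence $h[g]\ge-2\sigma-c\epsilon\sigma^{-c}$ on $\mathcal H_E$. Take $\sigma$ to be a small power of $\epsilon$. ∎

## 4. Positivity of the averaged stress-energy tensor

In Sections 4–6 we single out the coordinate $x^1$. Everything applies equally to the other spatial coordinates.

Fix $0\le w\in C_c^\infty(-1,1)$ with $\int w=1$, and put $\overline X^{\,\ell}=\int w(\sigma)X(\ell\sigma)\,d\sigma$. For $\eta=(\eta_0,\eta_1):\mathbb R\to\mathbb R^2$, with sums over $\mu,\nu\in\{0,1\}$, put

$$j(x)=\eta_\mu(x^1)\theta^{0\mu}(x),\qquad\pi(x)=\eta_\mu(x^1)\eta_\nu(x^1)\theta^{\mu\nu}(x),\qquad\pi_\eta=\int\pi(x)\,dx.$$

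**Proposition 4.** *For each $E$ there are $c,\alpha>0$ such that*
$$\overline{\pi_\eta}^{\,\ell}\ge-c\,\ell^{-\alpha}\quad\text{on }\mathcal H_E$$
*whenever $\ell\ge1$, $|\eta|\le1$ and $\operatorname{Lip}(\eta)\le1/\ell$.*

*Proof.* The claim is trivial for $E<m$. Assume it for $E$. We prove it for $E+m/2$, and we may take $\ell$ large. Put $\ell=r^5$ and $R=r^4$.

We split $H\pi_\eta=\iint h(y)\pi(x)$ into a near part and a far part. The near part is almost positive on time average, by a Morawetz identity. In the far part some energy lies away from $x$, so the induction hypothesis applies.

*Step 1: the near part.* Let $\varphi(u)=e^{-u^2}$, let $\phi$ be a bounded primitive of $\varphi$, and put $\varphi_{xy}=\varphi((x^1-y^1)/R)$. Consider

$$I=R\iint\phi\Big(\frac{x^1-y^1}R\Big)\eta_1(x^1)\,h(y)j(x)\,dx\,dy=O(R).$$

The conservation laws give

$$i[H,I]=\iint\varphi_{xy}\Big(h(y)\pi(x)-\big(\eta_0(x^1)h(y)+\eta_1(x^1)p(y)\big)j(x)\Big)+O(R/\ell).$$

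The error comes from derivatives of $\eta$. The inner bracket may be replaced by $j(y)$ at a further cost $O(R/\ell)$.

Since $\varphi$ is positive definite, $\iint\varphi_{xy}\,j(y)j(x)\ge0$. The time average of $i[H,I]$ over $\ell$ is $O(R/\ell)$. Therefore

$$\operatorname{Re}H\overline{\pi_\eta}^{\,\ell}\ge\operatorname{Re}\overline F^{\,\ell}-c/r,\qquad F=\iint(1-\varphi_{xy})\,h(y)\pi(x).\tag{7}$$

Averaging $F$ first over time $r$ changes $\overline F^{\,\ell}$ by $O(r/\ell)$. So it suffices to bound $\operatorname{Re}\overline F^{\,r}$ from below on $\mathcal H_{E+m/2}$.

*Step 2: localizing the far part.* For $a\in r^2\mathbb Z$, choose functions $u_a$ supported in $[a-r^2,a+r^2]$, with $\sum_a u_a^2=1$ and $\operatorname{Lip}(u_a)\le2/r^2$. Put

$$\pi_a=\pi_{u_a\eta},\qquad g_a(y)=\big(1-\varphi((y^1-a)/R)-r^{-2}\big)_+.$$

Then $g_a(y)=0$ for $|y^1-a|\le r^3$. Comparing kernels gives $F=\sum_ah[g_a]\pi_a+O(r^{-2})$.

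Let $\psi=\Psi[f]$ be a unit vector in $\mathcal H_{E+m/2}$, represented as in (3). Let $f_a$ be the restriction of $f$ to the configurations having a point with $|y^1-a|\le2r^2$. The number of points in a configuration is bounded, so $\sum_a\|f_a\|^2\lesssim1$.

By Lemma 1(a,c), we may replace $f$ by $f_a$ in the $a$-th term, with a negligible total error. By (4), $h[g_a]$ changes by $O(r/R)$ during time $r$. Hence

$$\langle\psi,\overline F^{\,r}\psi\rangle=\sum_a\langle\Psi[f_a],h[g_a]\,\overline{\pi_a}^{\,r}\,\Psi[f_a]\rangle+O(r^{-2}).\tag{8}$$

*Step 3: the induction hypothesis.* The region $2r^2\le|y^1-a|\le r^3/2$ contains at least $r/3$ disjoint corridors of the form $\{b<|y^1-a|<b+r^2\}$. For one of them, the configurations that meet it carry squared norm $\lesssim\|f_a\|^2/r$.

Discard these configurations. Give colour 1 to the points on the inner side of the corridor, and colour 2 to those on the outer side. By Lemma 2(a,b), the $a$-th term of (8) equals

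$$\langle\Psi_a',(\overline{\pi_a}^{\,r}\otimes h[g_a])\Psi_a'\rangle+O(r^{-1/2})\|f_a\|^2.$$

The vector $\Psi'_a$ has total energy at most $E+m$. Since $h[g_a]\Omega=0$, we may project its second factor onto $\Omega^\perp$. By the mass gap, the result lies in $\mathcal H_E\otimes\mathcal H_{E+m}$.

The operator $\overline{\pi_a}^{\,r}$ is at least $-cr^{-\alpha}$ on $\mathcal H_E$, by the induction hypothesis. The operator $h[g_a]$ is at least $-cr^{-\alpha}$ on $\mathcal H_{E+m}$, by Lemma 3(a). Both are uniformly bounded, so their tensor product is at least $-cr^{-\alpha}$. Summing over $a$ and using (7), we obtain

$$\operatorname{Re}H\overline{\pi_\eta}^{\,\ell}\ge-cr^{-\alpha}\quad\text{on }\mathcal H_{E+m/2}.$$

Finally, $[H,\overline{\pi_\eta}^{\,\ell}]=O(1/\ell)$ and $\pi_\eta\Omega=0$. Apply the last inequality to $H^{-1/2}\psi$, for $\psi\perp\Omega$. ∎

## 5. The asymptotic distribution of energy

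For $t\ge4$ and a bounded function $k$ of one variable $u$, put

$$C_t(k)=\int k(x^1/t)\,C(t,x)\,dx.$$

For smooth real $g$ with $g''$ compactly supported, define the uniformly bounded families

$$Q_t^0(g)=h_t(g-ug')+p_t(g'),\qquad Q_t(g)=\int w(\sigma)\,Q^0_{t+\sigma\sqrt t}(g)\,d\sigma.$$

For $k\in C_c^\infty(\mathbb R)$, put $S^0_t(k)=\theta^{11}_t(k)-2p_t(uk)+h_t(u^2k)$ and $S_t(k)=\overline{S_t^0(k)}^{\sqrt t}$. By (4), $t\dot Q_t^0(g)=S^0_t(g'')$. Hence

$$Q_t(g)=Q_t^0(g)+O(t^{-1/2}),\qquad t\dot Q_t(g)=S_t(g'')+O(t^{-1/2}).\tag{9}$$

If $k\ge0$, then $\sqrt k$ is Lipschitz. Apply Proposition 4 with $\ell=\sqrt t$ and with $\eta$ a multiple of $\sqrt{k(u)}\,(-u,1)$, where $u=x^1/t$. For suitable $c$ and $\alpha$ this gives

$$K_t(k):=\hat S_t(k)+ct^{-\alpha}\ge0.\tag{10}$$

Likewise $\pm\hat S_t(k_1)\le K_t(k)$ for a given $k_1$ with $|k_1|\le k$, if $c$ is large enough.

Let $\mathcal G$ be the set of smooth real functions $g$ with $g'$ compactly supported. For $g\in\mathcal G$, put $Y_t(g)=Q_t(g)-h_t(g)$. Then (4) gives

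$$\frac d{dt}\big(t\,h_t(g)\big)=Q_t^0(g),\qquad t\dot h_t(g)=Y_t(g)+O(t^{-1/2}).\tag{11}$$

**Approximate commutativity.** *For $g\in\mathcal G$, the operators $H$, $h_t(g)$ and $p_t(g)$ commute with one another and with every $S_t(k)$ up to $O(t^{-1/2})$. The same holds for the hatted operators.*

For the equal-time commutators this follows from (5) and (4). For the commutators with $S_t(k)$, first move $h_t(g)$ or $p_t(g)$ to the time $t+\sigma\sqrt t$, at a cost $O(t^{-1/2})$, and then apply (5). What remains is either a spatial derivative, which is $O(1/t)$, or the average of a time derivative, which is $O(t^{-1/2})$.

We also use the standard inequality $\|[K^{1/2},G]\|\lesssim\|G\|^{1/2}\|[K,G]\|^{1/2}$ for bounded $K\ge0$. If $G=O(1)$ and $[K,G]=O(t^{-1/2})$, it gives

$$\|K^{1/2}G\psi\|\lesssim\|K^{1/2}\psi\|+t^{-1/4}\|\psi\|.\tag{12}$$

**Proposition 5.** *For $g\in\mathcal G$, the operators $h_t(g)$ converge strongly on $\mathcal D$ to a limit $h^+(g)$, and $Y_t(g)\to0$ strongly. For $0\le k\in C_c^\infty$,*

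$$\int_4^\infty\Big(\|K_t(k)^{1/2}\psi\|^2+\|\hat Y_t(g)\psi\|^2\Big)\frac{dt}t\lesssim\|\psi\|^2.\tag{13}$$

*Proof.* Choose $g_0$ with $g_0''=k$. By (9) and (10), the bounded family $\hat Q_t(g_0)$ has derivative $K_t(k)/t\ge0$, up to a term integrable in norm. So it converges strongly, and the first part of (13) holds.

Every $g\in\mathcal G$ is a difference of two such convex functions, so $Q_t(g)$ converges strongly. By (11), $h_t(g)$ is asymptotically its Cesàro mean and has the same limit.

Next, take $k\ge|g''|$, and abbreviate $Y=\hat Y_t(g)$, $S=\hat S_t(g'')$ and $K=K_t(k)$. Then

$$t\frac d{dt}Y^2=-2Y^2+SY+YS+O(t^{-1/2}).$$

Since $\pm S\le K$, (12) gives

$$|\langle\psi,SY\psi\rangle|\le\|K^{1/2}\psi\|\,\|K^{1/2}Y\psi\|\lesssim\|K^{1/2}\psi\|^2+t^{-1/4}\|\psi\|^2.$$

Integrating against $dt/t$ proves the rest of (13). ∎

**Proposition 6.** *The operators $h^+(g)$ commute with each other and with $H$. On $\mathcal H_E$, each point of their joint spectrum has the form $g\mapsto\int g\,d\nu$, where $\nu$ is a positive measure with finite support in $[-1,1]$. Moreover, strongly on $\mathcal D$,*

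$$h^+(1)=H,\qquad h^+(u)=P^1,\qquad h^+(u^2)=\lim_{t\to\infty}\frac1t\int_0^t\theta^{11}[1](\tau)\,d\tau.\tag{14}$$

*Proof.* Commutativity follows from approximate commutativity, and positivity follows from Lemma 3(a).

If $k$ is bounded and vanishes near $[-1,1]$, then $C_t(k)A\Omega=[C_t(k),A]\Omega\to0$ for $A\in\mathcal Q$, by locality. So $C_t(k)\to0$ strongly on $\mathcal D$. Thus $h^+$ defines a positive map on $C[-1,1]$.

Suppose the configurations in (3) have at most $n$ points, and let $g_0,\dots,g_n\in C_c^\infty$ have disjoint supports. Consider a matrix element of $h_t(g_0)\cdots h_t(g_n)P_E$, with both vectors written as packets at time $t$. By Lemma 1(a) there are at most $n$ blocks. So two of the detectors share a block, whose diameter is then $\gtrsim t$. Hence $h^+(g_0)\cdots h^+(g_n)P_E=0$, and the support of $\nu$ has at most $n$ points.

The convergence $Y_t(g)\to0$ says that $p_t(k)\to h^+(uk)$ for $k\in C_c^\infty$. Taking $k=1$ near $[-1,1]$ gives $h^+(u)=P^1$. Taking $k(u)=u$ near $[-1,1]$ gives $p_t(k)\to h^+(u^2)$. For this $k$,

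$$\frac d{dt}\big(t\,p_t(k)\big)=p_t(k-uk')+\theta^{11}_t(k')=\theta^{11}[1](t)+o(1)$$

strongly. This proves (14). ∎

## 6. Two-cluster wave operators

**Proposition 7.** *Given $E$ and $a<b$, there are uniformly bounded operators $W_t:\mathcal H_E\otimes\mathcal H_E\to\mathcal H$ with the following properties.*

*(a) $W_t\to W$ and $W_t^*\to W^*$ strongly, for some operator $W$.*

*(b) Let $\Psi_t$ be a family of coloured packets at time $t$, with $\|f_t\|$ bounded. Suppose the points of colour 1 lie in $\{x^1\le at\}$ and those of colour 2 lie in $\{x^1\ge bt\}$. Let $X_t$ be a product, possibly empty, of operators $C_t(k)$. If $X_t\Psi_t\in\mathcal H_E$ and $X_t'\Psi_t'\in\mathcal H_E\otimes\mathcal H_E$, then*
$$W_tX_t'\Psi_t'-X_t\Psi_t\to0.$$

*Proof.* Put $\epsilon=(b-a)/6$. Choose $g_1,g_2\in\mathcal G$ with values in $[0,1]$ such that:

* $g_1=0$ on $u\le a+\epsilon$, and $g_1=1$ on $u\ge a+2\epsilon$;
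* $g_2=1$ on $u\le b-2\epsilon$, and $g_2=0$ on $u\ge b-\epsilon$.

Put $g=g_1+g_2-1$. Choose $k\in C_c^\infty$ with $k\ge|g_1''|+|g_2''|$, and write $K=K_t(k)$, $S=\hat S_t(g'')$ and $Y=\hat Y_t(g)$.

On $\mathcal H\otimes\mathcal H$, put $\mathsf h=\hat h_t(g_1)\otimes1+1\otimes\hat h_t(g_2)$. Define $\mathsf Q$, $\mathsf Y$ and $\mathsf S$ in the same way from $Q_t(g_i)$, $Y_t(g_i)$ and $S_t(g_i'')$. Put $\mathsf K=K\otimes1+1\otimes K$. The estimate (13) holds for $\mathsf K$ and $\mathsf Y$ as well.

Take $\delta$ from the frame at energy $E+1$, and take $J$ from Lemma 2(c) at an energy above $\operatorname{supp}\kappa$. Choose $\zeta_0,\zeta_1,\zeta_2\in C_c^\infty(-\delta,\delta)$ with $\zeta_0(0)=1$ and $\zeta_{i+1}=1$ near $\operatorname{supp}\zeta_i$. Define

$$\Theta_t=\zeta_1(\mathsf h)\zeta_0(\mathsf Q),\qquad W_t=J_t\Theta_t.$$

*Proof of (b).* By Lemma 2(b), both $\mathsf hX_t'\Psi_t'$ and $\mathsf QX_t'\Psi_t'$ tend to $0$. Hence $(\Theta_t-1)X_t'\Psi_t'\to0$. Now apply Lemma 2(c).

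*Proof of (a).* By (9), (11) and approximate commutativity,

$$t\dot\Theta_t=\mathsf S\,\zeta_1(\mathsf h)\zeta_0'(\mathsf Q)+\mathsf Y\,\zeta_1'(\mathsf h)\zeta_0(\mathsf Q)+O(t^{-1/2}).$$

The supports of $\zeta_1'$ and $\zeta_0$ are disjoint. So $\gamma(u,v)=\zeta_1'(u)\zeta_0(v)/(v-u)$ belongs to $C_c^\infty(\mathbb R^2)$. Put

$$G_1=\zeta_1(\mathsf h)\zeta_0'(\mathsf Q),\qquad G_2=\iint\check\gamma(\lambda,\lambda')\,e^{i\lambda\mathsf h}e^{i\lambda'\mathsf Q}\,d\lambda\,d\lambda'.$$

Since $\mathsf Y=\mathsf Q-\mathsf h$, we get

$$t\dot\Theta_t=\mathsf SG_1+\mathsf YG_2\mathsf Y+O(t^{-1/2}).\tag{15}$$

Let $\Xi\in\mathcal H_E\otimes\mathcal H_E$ be a unit vector, and let $\Xi_1$ be any of $\Theta_t\Xi$, $G_1\Xi$ and $G_2\mathsf Y\Xi$. Then $\zeta_2(\mathsf h)\Xi_1=\Xi_1$. By approximate commutativity with $H\otimes1$ and $1\otimes H$, the vector $\Xi_1$ is within $O(t^{-1/2})$ of $\mathcal H_{E+1}\otimes\mathcal H_{E+1}$.

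By Lemma 3(c), $\Xi_1$ is therefore within $O(t^{-1/2})$ of a coloured packet at time $t$. Its points of colour 1 lie in $\{x^1<(a+2\epsilon)t\}$, and its points of colour 2 lie in $\{x^1>(b-2\epsilon)t\}$. We have $g=g_1$ near the first region and $g=g_2$ near the second.

For $|t'-t|\lesssim t^{3/4}$, Lemma 2 now gives the following, each up to $O(t^{-1/2})$:

$$\begin{gathered}J_{t'}\Xi_1=J_t\Xi_1,\qquad J_{t'}\mathsf S\,\Xi_1=SJ_{t'}\Xi_1,\qquad J_{t'}\mathsf Y\Xi_1=YJ_{t'}\Xi_1,\\ \|K^{1/2}J_{t'}\Xi_1\|^2\le\|\mathsf K^{1/2}\Xi_1\|^2.\end{gathered}\tag{16}$$

Combine (15) and (16) with $\pm S\le K$ and (12). For a unit vector $\psi\in\mathcal H$ we obtain

$$t\,|\langle\psi,J_{t'}\dot\Theta_t\Xi\rangle|\lesssim\|K^{1/2}\psi\|\,\|\mathsf K^{1/2}\Xi\|+\|Y\psi\|\,\|\mathsf Y\Xi\|+t^{-1/4}.$$

Divide the time axis at the points $n^4$, $n\in\mathbb N$. For $n^4\le t_1<t_2\le(n+1)^4$,

$$W_{t_2}-W_{t_1}=(J_{t_2}-J_{t_1})\Theta_{t_2}+\int_{t_1}^{t_2}J_{t_1}\dot\Theta_t\,dt.$$

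The first term is $O(n^{-2})$, by (16). Summing over the intervals gives, for all $t_1<t_2$,

$$|\langle\psi,(W_{t_2}-W_{t_1})\Xi\rangle|\lesssim\int_{t_1}^{t_2}\Big(\|K^{1/2}\psi\|\|\mathsf K^{1/2}\Xi\|+\|Y\psi\|\|\mathsf Y\Xi\|\Big)\frac{dt}t+t_1^{-1/4}.$$

Apply the Cauchy–Schwarz inequality and (13). As $t_1\to\infty$, the right side tends to $0$ uniformly in $\psi$ for fixed $\Xi$, and uniformly in $\Xi$ for fixed $\psi$. This proves (a). ∎

## 7. A Mourre estimate

Let $\Pi=\sum_i\theta^{ii}[1]$ and $\Sigma=\operatorname{Sp}P\setminus\{0\}$. For $q\in\Sigma$, define

$$\rho(q)=\lim_{\epsilon\downarrow0}\ \inf\{\langle\psi,\Pi\psi\rangle:\ \|\psi\|=1,\ \psi\in1(|P-q|<\epsilon)\mathcal H\}.$$

This function is locally bounded and lower semicontinuous. Let $\mathcal T$ be the set of finite sums of eigenvalues of $M|_{\mathcal K}$. It is countable, since $\mathcal H$ is separable.

**Proposition 8.** *We have $\rho(q)\ge|\mathbf q|^2/q^0$. The inequality is strict unless the mass of $q$ belongs to $\mathcal T$.*

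*Proof.* Choose unit vectors $\psi_n$ whose spectral supports shrink to $q$, with $\langle\psi_n,\Pi\psi_n\rangle\to\rho(q)$. Averaging $\Pi$ over a fixed time does not change this limit.

Apply Proposition 4 in each direction $i$, with the constant covector $\eta=(-v_i,1)/2$, where $v=\mathbf q/q^0$. It gives

$$\overline\Pi^{\,\ell}\ge2v\cdot\mathbf P-|v|^2H-c\ell^{-\alpha}.$$

This proves the first assertion.

For the second, we show the following. If the mass $\mu$ of $q$ is not an eigenvalue of $M$, then

$$q=q_1+q_2\quad\text{and}\quad\rho(q)\ge\rho(q_1)+\rho(q_2)\quad\text{for some }q_1,q_2\in\Sigma.\tag{17}$$

This suffices. The function $|\mathbf q|^2/q^0$ is subadditive, and it is additive only on parallel vectors, whose masses add. So if $\rho(q)=|\mathbf q|^2/q^0$, then $q_1$ and $q_2$ are parallel and satisfy the same equality. Since $q_i^0\le q^0-m$, induction on the energy gives $\mu\in\mathcal T$.

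*Step 1: configurations of bounded diameter do not contribute.* For $\Xi\in\mathcal H$, put

$$\|\Xi\|_*^2=\sup_{\|\psi\|=1}\int|\langle e^{-ix\cdot\mathbf P}\Xi,\psi\rangle|^2dx.$$

By Plancherel's theorem, this is $(2\pi)^s$ times the supremum of the density of the spectral measure of $\mathbf P$ in $\Xi$. In particular, it is at most $\int|\langle\Xi,e^{-ix\cdot\mathbf P}\Xi\rangle|\,dx$.

Let $1_\epsilon=1(|M-\mu|<\epsilon)$. These projections tend strongly to $0$ as $\epsilon\to0$. We claim that $\|1_\epsilon B\Omega\|_*\to0$ for every creator $B$.

By (2) and dominated convergence, mollifying $B$ over the Lorentz group approximates $B\Omega$ in the norm $\|\cdot\|_*$. The projection $1_\epsilon$ is a contraction for this norm. So we may assume that $B\Omega$ is a smooth vector for the Poincaré group.

On $\Omega^\perp$, let $Z_i=H^{-1/2}N_iH^{-1/2}$, where the $N_i$ generate the boosts. These operators commute with $M$ and satisfy $[Z_i,k(\mathbf P)]=\pm i(\partial_ik)(\mathbf P)$. Every test function $k_0$ equals $\partial_1\cdots\partial_sk$ for some $k$ with $\|k\|_\infty\le\|k_0\|_1$. Expanding the $s$-fold commutator therefore gives

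$$\|1_\epsilon B\Omega\|_*\lesssim\sum_{l\le s}\ \sum_{i_1,\dots,i_l}\|1_\epsilon Z_{i_1}\cdots Z_{i_l}B\Omega\|\to0.$$

Apply the claim to the products of translates of the $L_i^*$, and use dominated convergence in their relative positions. It follows that, for each $r$, the restriction of $\Phi\psi_n$ to configurations of diameter at most $r$ tends to $0$.

*Step 2: splitting.* Write $\psi_n=\Psi[f_n]$. In this step, measure diameters in the maximum norm. We can choose $r_n\to\infty$ so slowly that the conclusion of Step 1 holds with $r=r_n$.

We can also arrange that $f_n$ has norm $o(1)$ on the configurations having some coordinate difference $|y_j^i-y_l^i|$ in $(r_n,r_n^2]$. This follows from the pigeonhole principle, applied to a slowly growing number of the scales $2^{2^N}$. Discard those configurations.

Write the rest as $f_n^{\rm small}+f_n^{\rm large}$, according to whether the diameter is at most $r_n$ or exceeds $r_n^2$. The vector $\Psi[f_n^{\rm small}]$ is asymptotically orthogonal to $\psi_n$ by Step 1, and to $\Psi[f_n^{\rm large}]$ by Lemma 1. Hence it tends to $0$.

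Colour each large configuration as follows. Let $i$ be the first coordinate in which its extent exceeds $r_n$. Give colour 1 to the points with $y_j^i\le\min_ly_l^i+r_n$, and colour 2 to the others. Both colours occur. Since no coordinate difference lies in $(r_n,r_n^2]$, the colouring is $r_n$-stable for large $n$.

Lemma 2(a) now gives vectors $\Psi_n'\in\Omega^\perp\otimes\Omega^\perp$, of uniformly bounded energy, with

$$\|\Psi_n'\|\to1,\qquad(P'-q)\Psi_n'\to0,\qquad\langle\Psi_n',\Pi'\Psi_n'\rangle\to\rho(q).$$

After a change of norm $o(1)$, we may assume that $|P'-q|\le\epsilon_n\to0$ on $\Psi_n'$.

*Step 3: the lower bound.* Let $\rho_0<\rho$ be continuous on the compact part of $\Sigma$ that occurs here. By compactness, $\Pi\ge\rho_0(P)$ on the spectral subspace of each of its subsets of sufficiently small diameter.

Decompose $\Psi_n'$ according to small spectral cells of $1\otimes P$. The operator $\Pi\otimes1$ commutes with this decomposition, and on each piece $P\otimes1$ is confined to a small set. The same argument applies with the two factors exchanged. So, for large $n$,

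$$\langle\Psi_n',\Pi'\Psi_n'\rangle\ge\langle\Psi_n',(\rho_0(P)\otimes1+1\otimes\rho_0(P))\Psi_n'\rangle.$$

Along a subsequence, the joint spectral measures of $P\otimes1$ and $1\otimes P$ in $\Psi_n'$ converge to a probability measure $\nu$ on $\{q_1+q_2=q\}\subset\Sigma\times\Sigma$. Letting $\rho_0$ increase to $\rho$ gives

$$\rho(q)\ge\int\big(\rho(q_1)+\rho(q_2)\big)\,d\nu.$$

This proves (17). ∎

## 8. Proof of Theorem A

### 8.1 Localization of one-particle states

Let $\xi\in\mathcal K\cap\mathcal H_E$. Let $g:\mathbb R^s\to[0,1]$ be smooth, equal to $0$ near the velocity support of $\xi$, and equal to $1$ outside a compact subset of $V$. We claim that

$$h[g(\cdot/t)](t)\,\xi\to0.$$

By uniform boundedness we may assume $M\xi=\mu\xi$. Put $\omega_\mu(\mathbf q)=(\mu^2+|\mathbf q|^2)^{1/2}$. Choose $k\in C_c^\infty(\mathbb R^s)$ with $|k|\le1$ and $k(\mathbf P)\xi=\xi$, such that $\nabla\omega_\mu(\operatorname{supp}k)$ misses $\operatorname{supp}g$.

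Given $\epsilon>0$, choose a creator $B$ with $B\Omega\in\mathcal H_{E+1}$ and $\|B\Omega-\xi\|<\epsilon$. For all $t$, the vector

$$e^{it(H-\omega_\mu(\mathbf P))}k(\mathbf P)B\Omega=\int k_t(x)B(t,x)\Omega\,dx$$

is within $\epsilon$ of $\xi$. Here $k_t$ is a Klein–Gordon wave packet. By non-stationary phase it is concentrated, up to $O(t^{-\infty})$, at distance $\gtrsim t$ from $t\operatorname{supp}g$. Lemma 1 proves the claim.

Now apply Lemma 3(b) at time $t$, with $\zeta(0)=1$. It gives packet operators $A_t$ with $A_t\Omega\to\xi$. Their coefficients are bounded, their points lie in $t\{g<1\}$, and their energy transfer is at most $E+m/2$. We call these *packet families*.

Restrict the time integrals to $|\tau_j|\le\sqrt t$, and replace the creators by their approximants of radius $\sqrt t$. This changes $A_t$ by $O(t^{-\infty})$ on states of bounded energy, and produces a $V$-family.

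### 8.2 Scattering states

Let $A_{j,t}$ be polynomially bounded operators localized over the sets $tV_j$, where the $V_j$ have disjoint closures. By (1),

$$\|A_{1,t}\cdots A_{n,t}\Omega\|^2=\prod_j\|A_{j,t}\Omega\|^2+O(t^{-\infty}).\tag{18}$$

So the asymptotic behaviour of the product depends only on the $\xi_j$, and we may use packet families.

By multilinearity, we may assume that the velocity supports have diameters much smaller than their mutual distances. Then every subfamily with at least two members is divided into two non-empty parts by a slab $\{a\le v^i\le b\}$ that meets none of its supports.

Divide the whole family in this way. By induction on $n$, the products over the two parts, applied to $\Omega$, converge to vectors $\Xi_1$ and $\Xi_2$. By Proposition 7, the whole product converges, and its limit is

$$\Xi_1\times\Xi_2=W(\Xi_1\otimes\Xi_2).\tag{19}$$

This proves part 1.

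The velocity has absolutely continuous spectrum on $\mathcal K$, by boost covariance. Hence products with disjoint velocity supports are total in $\Gamma(\mathcal K)$. The same is true of products whose supports have disjoint projections on a given axis.

Consider the scalar product of two scattering states. By (18) and multilinearity, we may assume that each one-particle vector has its velocity support inside one open cube of a fine grid. Then (1) factorizes the scalar product over the cubes, and this gives the Fock scalar product. So $\mathcal W$ is an isometry.

A translate of a $V$-family is a family for the translated vector, with $V$ slightly enlarged. So $\mathcal W$ intertwines the translations. Call its range $\mathcal H^{\rm out}$.

We need one more fact:

$$\begin{gathered}\text{if }\psi\in\mathcal H^{\rm out}\cap\mathcal D\text{ and }h^+(g)\psi=0\text{ whenever }\operatorname{supp}g\subset(a,\infty),\\ \text{then }\psi\in\mathcal W\,\Gamma\big(1(P^1/H<a)\mathcal K\big).\end{gathered}\tag{20}$$

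To prove it, take $\xi_1,\dots,\xi_n$ whose velocity supports have disjoint projections on the first axis, with that of $\xi_1$ in $(a,\infty)$. Choose $g$ supported in $(a,\infty)$, equal to $1$ near the projection for $\xi_1$ and to $0$ near the others.

Commute $h_t(g)$ through the packet families, using (T) and almost locality. This gives

$$h^+(g)(\xi_1\times\dots\times\xi_n)=H\xi_1\times\xi_2\times\dots\times\xi_n.$$

These vectors are orthogonal to $\psi$. They are total in the orthogonal complement, within $\mathcal H^{\rm out}$, of the subspace in (20). This proves (20), and its mirror image is proved in the same way.

### 8.3 Completeness

Clearly $\mathcal H_0=\mathbb C\Omega\subset\mathcal H^{\rm out}$. Assume $\mathcal H_E\subset\mathcal H^{\rm out}$, and put $E'=E+m/2$. We show that $\mathcal H_{E'}\subset\mathcal H^{\rm out}$.

*States whose energy moves with at least two velocities.* Let $a<b$. Take $g_0,k\in\mathcal G$ with values in $[0,1]$, such that $g_0=1$ on $[a,b]$, $k=1$ near $(-\infty,a]$, and $k=0$ near $[b,\infty)$. Let $\phi\in\mathcal H_{E'}$ satisfy $h^+(g_0)\phi=0$. We claim that

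$$h^+(k)\,h^+(1-k)\,\phi\in\mathcal H^{\rm out}.\tag{21}$$

By Lemma 3(b), $\phi=\lim\Psi_t$ for packets $\Psi_t$ at time $t$ with no point in $\{at\le x^1\le bt\}$. Give colour 1 to the points on the left and colour 2 to those on the right. The vectors $\Psi_t'$ are bounded and have total energy at most $E+m$. Let $\Psi'$ be a weak limit point.

For $X_t=h_t(k)h_t(1-k)$, Lemma 2(b) gives $X_t'\Psi_t'=(H\otimes H)\Psi_t'+o(1)$. Apply Proposition 7, with a large energy bound. Since $W_t^*$ converges strongly,

$$h^+(k)\,h^+(1-k)\,\phi=W\Xi,\qquad\Xi=(H\otimes H)\Psi'.$$

The vector $\Xi$ lies in $\Omega^\perp\otimes\Omega^\perp$ and has total energy at most $E+m$. Hence

$$\Xi\in\mathcal H_E\otimes\mathcal H_E\subset\mathcal H^{\rm out}\otimes\mathcal H^{\rm out}.$$

By Lemma 2(b), $h^+(g)\otimes1$ annihilates $\Xi$ when $\operatorname{supp}g\subset(a,\infty)$. Likewise, $1\otimes h^+(g)$ annihilates it when $\operatorname{supp}g\subset(-\infty,b)$.

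By (20), $\Xi$ lies in the closed span of tensor products $\Xi_1\otimes\Xi_2$ of scattering states, with $v^1<a$ for all particles of $\Xi_1$ and $v^1>b$ for all particles of $\Xi_2$. Each $\Xi_i$ can be taken to contain at most $E/m$ particles, each of energy at most $E$. Their packet families then have uniformly bounded energy, so a single operator $W$ serves for all of them. Now (19) proves (21).

The vectors (21) are dense in the joint spectral subspace of $h^+|_{\mathcal H_{E'}}$ for the set

$$\{\nu:\ \nu(g_0)=0,\ \nu(k)>0,\ \nu(1-k)>0\}.$$

Countably many such sets cover all the finitely supported measures with at least two atoms.

*The remaining states.* Let $\mathcal N=\mathcal H_{E'}\cap(\mathcal H^{\rm out})^\perp$. This subspace is translation invariant. By Proposition 6 and (21), it lies in the spectral subspace of the measures with at most one atom. Such measures satisfy $\nu(1)\nu(u^2)=\nu(u)^2$.

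This holds for each coordinate direction. So (14) gives

$$\lim_{t\to\infty}\frac1t\int_0^t\langle\psi,\Pi(\tau)\psi\rangle\,d\tau=\langle\psi,|\mathbf P|^2H^{-1}\psi\rangle,\qquad\psi\in\mathcal N.\tag{22}$$

Suppose $\mathcal N\ne0$. Since $\mathcal N$ is orthogonal to $\mathcal K$ and $\Omega$, and $\mathcal T$ is countable, we have $1_{\mathcal T}(M)\mathcal N=0$. So the spectrum of $P|_{\mathcal N}$ contains a point $q\in\Sigma$ whose mass is not in $\mathcal T$.

Take a unit vector $\psi\in\mathcal N$ with spectral support sufficiently close to $q$. By Proposition 8, $\langle\psi,\Pi(\tau)\psi\rangle$ exceeds the right side of (22) by a fixed positive amount for all $\tau$. This contradicts (22).

Hence $\mathcal N=0$. The induction is complete, and part 2 follows.

### 8.4 Convergence of detectors

On a given $\mathcal H_E$, any detector agrees as a form with a detector in $\mathcal Q$. So assume $C\in\mathcal Q$. If $M\xi=\mu\xi$, then

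$$C[1](t)\,\xi=e^{it(H-\omega_\mu(\mathbf P))}C[1]\xi.$$

By part 2, the operator $H-\omega_\mu(\mathbf P)$ on $\Omega^\perp$ is absolutely continuous on the orthogonal complement of its kernel, and this kernel is $1_{\{\mu\}}(M)\mathcal H$. Hence $C[1](t)\xi\to C^+\xi$ weakly. The operator $C^+$ commutes with $P$, so it does not enlarge velocity supports.

For a state of the form (19), Proposition 7(b) gives

$$C[1](t)(\Xi_1\times\Xi_2)=W_t\big(C[1](t)\Xi_1\otimes\Xi_2+\Xi_1\otimes C[1](t)\Xi_2\big)+o(1).$$

Since $W_t^*$ converges strongly, induction on the number of particles gives the asserted weak limit on scattering states. Uniform boundedness and part 2 extend it to $\mathcal D$. This completes the proof of Theorem A. ∎

## 9. Proof of Theorem B

Fix $E$. Conditions (T) and (F) give $h[1]=H$, as in §3.2.

*Step 1: a bounded detector that sees every state.* Choose a real Schwartz function $f$ on spacetime with $\int f=1$, whose Fourier transform has compact support in $\{|q^0|\le m/4\}$. Then $h_f[1]=H$.

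Take even hermitian approximants $h^{(r)}$ of $h$, and put

$$b_j=\big(h^{(2^j)}-\omega_0(h^{(2^j)})\big)_f,\qquad d_j=b_{j+1}-b_j.$$

These operators are bounded and self-adjoint. They annihilate $\Omega$, by the mass gap. For every $E'$ and $N$ we have $\||d_j|P_{E'}\|=\|d_jP_{E'}\|=O(2^{-Nj})$.

We claim that the form $X=\sum_j2^j|d_j|$ is a detector. The terms with $2^j>\sqrt r$ contribute $O(r^{-\infty})$ at bounded energy. The other $d_j$ are within $O(r^{-\infty})$ in norm of $\mathfrak A(O_r)$. So are their absolute values, by the inequality

$$\||A|^\beta-|B|^\beta\|\le\|A^2-B^2\|^{\beta/2}\qquad(A=A^*,\ B=B^*,\ 0<\beta\le2).$$

This proves the claim. Condition (F) for $X$ now gives

$$\sup_{\omega\in\mathcal S_E}\int|\omega((h_f-b_j)(x))|\,dx\lesssim2^{-j}.$$

Fix a large $j$, and put $b=b_j$. Then $\int\langle\psi,b(x)\psi\rangle\,dx\ge m/2$ for all unit vectors $\psi\in\mathcal H_E\cap\Omega^\perp$.

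The operators $|b|^{1/2}$ and $b^2$ are also detectors, and $|b|\le\sigma^{1/2}|b|^{1/2}+\sigma^{-3}b^4$ for every $\sigma>0$. Apply (F) and take $\sigma$ small. We obtain $c_1,c_2>0$ such that, for all these $\psi$,

$$\int\langle\psi,b^4(x)\psi\rangle\,dx\ge c_1,\qquad0<Z_\psi:=\int\langle\psi,b^2(x)\psi\rangle\,dx\le c_2.\tag{23}$$

*Step 2: conditioning on a click.* Let $\mathcal L$ be the set of smeared local operators with compact energy-momentum transfer and with energy transfer in $(-\infty,-m/2]$. For $L\in\mathcal L$, the operator $Lb\in\mathcal Q$ lowers the energy by at least $m/4$.

Suppose that (D) fails at energy $E$. Then there is a net of unit vectors $\psi_\iota\in\mathcal H_E\cap\Omega^\perp$ such that

$$\int\|(Lb)(x)\psi_\iota\|^2dx\to0\qquad\text{for every }L\in\mathcal L.$$

Consider the states

$$\omega_\iota(A)=Z_{\psi_\iota}^{-1}\int\langle\psi_\iota,(bAb)(x)\psi_\iota\rangle\,dx.$$

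They belong to $\mathcal S_{E+m}$. By (N), they have a normal weak* limit point $\omega$.

By (23), $Z_{\psi_\iota}\ge c_1/\|b\|^2$. Hence $\omega(L^*L)=0$ for all $L\in\mathcal L$. The vectors $L^*\Omega$ are total in $\Omega^\perp$, so the normal state $\omega$ is the vacuum state. Thus $\omega(b^2)=0$.

But (23) gives $\omega_\iota(b^2)\ge c_1/c_2$ for all $\iota$. This contradiction proves (D). ∎

## Appendix. The singular continuous spectrum of space translations

Dybalski [D2, §5] showed that the singular continuous Arveson spectra of the space translations $\beta$, and of their transposes $\beta^*$, are contained in $\{0\}$. He asked whether they are always empty.

Here we work in his setting: an irreducible, local, translation covariant net with the spectrum condition and a vacuum vector. We assume no mass gap and none of (T), (F), (N) or (D).

**Theorem C.** *Let $A$ be local and norm differentiable under translations. For every state $\omega$ of bounded energy,*
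$$\int|\nabla_x\,\omega(A(x))|^2dx\le c_A\,\omega(H).$$
*Consequently, $\operatorname{Sp}_{\rm sc}\beta=\operatorname{Sp}_{\rm sc}\beta^*=\emptyset$ for $s\ge3$.*

*Proof.* We may assume $A=A^*$. Let $G=H\pm P^i\ge0$. The operator $A_G=i[G,A]$ is local. For real $k\in C_c^\infty(\mathbb R^s)$ and $\lambda\in\mathbb R$, Taylor's formula gives

$$0\le\omega\big(e^{-i\lambda A[k]}Ge^{i\lambda A[k]}\big)\le\omega(G)+\lambda\,\omega(A_G[k])+\tfrac12\lambda^2\|[A[k],A_G[k]]\|.$$

By locality, the last norm is at most $c_A\|k\|_2^2$. Optimizing in $\lambda$ gives $|\omega(A_G[k])|^2\lesssim\omega(H)\|k\|_2^2$. Taking the difference of the two choices of $G$ proves the estimate.

Now let $\omega_0(A)=0$, and put $u(x)=\omega(A(x))$. This function tends to $0$ at infinity, by locality and irreducibility. Its Fourier transform has compact support, and $q_j\hat u\in L^2$ for each $j$.

For $s\ge3$, the function $|\mathbf q|^{-1}$ is locally square integrable. So $\hat u$ agrees away from the origin with a function $v\in L^1$. The difference $u-\check v$ is a polynomial that tends to $0$ at infinity. Hence $\hat u=v\in L^1$.

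Such operators $A$ are dense in $\ker\omega_0$, which is the continuous subspace of [D2]. So the continuous and absolutely continuous subspaces of $\beta$ coincide.

For $\beta^*$, take functionals of bounded energy that vanish on $1$, and smear them with compactly supported test functions on spacetime. These are dense in the continuous subspace of $\beta^*$. Moving the smearing onto an arbitrary local operator reduces the claim to the case just proved. ∎

The estimate replaces the weight $|\mathbf q|^{s+1+\epsilon}$ in Buchholz's bound [B1] by $|\mathbf q|^2$.
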